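\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\title[A product inequality for linear forms in logarithms]
{A product inequality for simultaneous linear forms in logarithms of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

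\begin{document}

\begin{abstract}
Let $\Lambda_1,\dots,\Lambda_t$ be independent linear forms, with algebraic
coefficients and constant terms, in $n$ complex or $p$-adic logarithms of
algebraic numbers. We give an explicit upper bound for the product of the
numbers $\log^+(1/|\Lambda_i|)$. It implies Gaudron's lower bound for
$\max_i|\Lambda_i|$ in a stronger form. For independent logarithms, the constant
$(4n)^{91n^2}$ becomes $n^{O(1)}(c\log 9t)^{n/t}$ with $c$ absolute, up to a
further factor $n^{n/t}$ if the parameter measuring the smallness of the
logarithms is large. A factor $(\log\log a)^{1/t}$ disappears, and arbitrary
$p$-adic units are allowed. For $t=1$ we obtain a constant $c^n$, as in
Matveev's theorem, for algebraic coefficients. The proof uses no Kummer descent.
It compares two estimates for the growth of the rank of an evaluation map.
\end{abstract}

\maketitle
\tableofcontents

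\section{Introduction}

The subject of this article is the simultaneous smallness of $t$ numbers
\[
\Lambda_i=\beta_{i,0}+\beta_{i,1}u_1+\dots+\beta_{i,n}u_n\qquad(1\le i\le t),
\]
where the $\beta_{i,j}$ are algebraic and the $u_j$ are complex or $p$-adic
logarithms of algebraic numbers. One usually asks for a lower bound for
$\max_i|\Lambda_i|$. We deduce one from an inequality in which each form is
counted at its own size.

For $t\ge2$ the question was studied by Ramachandra \cite{Ra}, Loxton \cite{Lo}
and Dong \cite{Do}, and on general commutative groups by Philippon \&
Waldschmidt \cite{PW} and Hirata-Kohno \cite{HK}. The closest work is that of
Gaudron \cite{Ga}, who treats all $t$ and all places. His constant is
$(4n)^{91n^2}$. Loxton's is $(16nD)^{200n}$, for complex logarithms and a field of
degree $D$. For one complex form, Waldschmidt \cite[Theorem 9.1]{Wa} has
$2^{26n}n^{3n}$. A constant $c^n$ was reached by Matveev \cite{Ma}, and by Yu
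\cite{Yu} at finite places, for one homogeneous form with rational coefficients.
Gaudron raises the problem of bringing Matveev's improvement to his setting
\cite[\S2.2]{Ga}. The recent bounds of \cite{Ch,CC}, which build on \cite{OA},
have very small exponents for fixed logarithms, but they are ineffective.

The general statement is in \S\ref{s:main}. Here is its simplest complex case. We
write $h$ for the absolute logarithmic Weil height.

\begin{theo}\label{t:intro}
Let $k\subset\C$ be a number field of degree $D$. Let $u_1,\dots,u_n\in\C$ be
linearly independent over $\Q$, with $\alpha_j=e^{u_j}\in k$. Let
$\beta_{i,j}\in k$, the matrix $(\beta_{i,j})_{1\le i\le t,\,1\le j\le n}$ having
rank $t\ge1$. Suppose that
\[
A_j\ge\max\{Dh(\alpha_j),e|u_j|\},\qquad \log B\ge D\max_{i,j}\{1,h(\beta_{i,j})\},
\]
and put $\Omega=eD\log(eD)\prod_j(1+A_j)$ and $\fb=\log(eB)+D\log\Omega$. Then
\[
\prod_{i=1}^t\log^+\frac1{|\Lambda_i|}\le 2^{36}(2^{25}\log9t)^n\,(2^{27}n^3\fb)^t\,\Omega .
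\]
In particular
$\log\max_i|\Lambda_i|\ge-2^{63}n^3(2^{25}\log9t)^{n/t}\,\Omega^{1/t}\,\fb$.
\end{theo}

The last constant is at most exponential in $n$. It is $e^{o(n)}$ as soon as
$t\to\infty$, and it is $O(n^3)$ when $n/t$ is bounded. If all the $h(\alpha_j)$
and $|u_j|$ are at most $\log a$, the dependence on $a$ is
$(\log a)^{n/t}\log\log a$, against $(\log a)^{n/t}(\log\log a)^{1+1/t}$ in
\cite{Ga}. I know of no earlier bound for the product.

The proof follows Baker's method, except that we extrapolate the rank of an
evaluation map rather than the zeros of one function. The zero estimate is
replaced by a lower bound for this rank (Proposition \ref{p:rank}), which is the
main new ingredient. The ideas taken from elsewhere are credited in
\S\ref{s:rank} and \S\ref{s:outline}.

\section{Main statement}\label{s:main}

\subsection{}
Let $p$ be a prime or $\infty$, with $\C_\infty=\C$. Let $k\subset\C_p$ be a
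number field of degree $D$, and let $|\cdot|$ be the usual absolute value of
$\C_p$. For finite $p$ put $r_p=p^{-1/(p-1)}\ge1/2$. A sum over $\sigma$ runs over
the $D$ embeddings of $k$ in each $\C_{p'}$, $p'\le\infty$. Thus
$\sum_\sigma\log|\sigma x|=0$ and $\sum_\sigma\log^+|\sigma x|=Dh(x)$ for
$x\in k^\times$.

Let $\alpha_1,\dots,\alpha_n\in k^\times$ and $E\ge e$. For $\lambda\in\Z^n$ write
$\alpha^\lambda=\prod\alpha_j^{\lambda_j}$.
\begin{itemize}
\item If $p=\infty$, let $u_j$ be any logarithm of $\alpha_j$, let
$A_j\ge\max\{Dh(\alpha_j),E|u_j|\}$, and put $g=1$.
\item If $p<\infty$, assume $|\alpha_j|=1$. Let $u_j$ be the $p$-adic logarithm of
$\alpha_j$, let $A_j\ge Dh(\alpha_j)$, and let $g$ be the index in $\Z^n$ of the
group $\{\lambda:|\alpha^\lambda-1|\le r_p/E\}$.
\end{itemize}
Let $\beta_{i,j}\in k$ for $1\le i\le t$ and $0\le j\le n$, define $\Lambda_i$ as
above, and let $\log B\ge D\max_{i,j}\{1,h(\beta_{i,j})\}$. Put
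\[
\rho=\max\{n,\log E\},\quad \omega_j=1+\frac{nA_j}{\rho},\quad
\fa_0=1+\frac D\rho\log\Bigl(e+\frac D\rho\Bigr),\quad
\Omega=g\,\fa_0\,\omega_1\cdots\omega_n .
\]
We speak of the \emph{rational case} when all the $\beta_{i,j}$ are rational and
all the $\beta_{i,0}$ vanish. Put
\[
\fb=\log(BE)\ \text{ in the rational case},\qquad
\fb=\log(BE)+D\log\Omega\ \text{ otherwise}.
\]

\begin{theo}\label{t:main}
Suppose that $u_1,\dots,u_n$ are linearly independent over $\Q$ and that the
matrix $(\beta_{i,j})_{1\le i\le t,\,1\le j\le n}$ has rank $t\ge1$. Then no
$\Lambda_i$ vanishes, and
\begin{equation}\label{e:prod}
\prod_{i=1}^t\max\Bigl\{1,\frac{\log(1/|\Lambda_i|)}{2^{27}n^3\fb}\Bigr\}
\le2^{36}(2^{25}\log9t)^n\,\Omega .
\end{equation}
In particular
\begin{equation}\label{e:max}
\log\max_i|\Lambda_i|\ge-2^{63}n^3(2^{25}\log9t)^{n/t}\,\Omega^{1/t}\,\fb .
\end{equation}
\end{theo}

Without the independence hypotheses we have the following.

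\begin{coro}\label{c:dep}
Let $(u_j)_{j\in I}$ be a basis of $\Q u_1+\dots+\Q u_n$, with $n'$ elements.
Express the $\Lambda_i-\beta_{i,0}$ in this basis, and suppose that the resulting
matrix has rank $t'\ge1$. Let $g'$ and $\Omega'$ be the numbers $g$ and $\Omega$ of
the subfamily indexed by $I$, and let $A=\max\{1,A_1,\dots,A_n\}$. Then
\[
\log\max_i|\Lambda_i|\ge-2^{66}n^6(2^{25}\log9t')^{n'/t'}\,\Omega'^{\,1/t'}
\bigl(\log(BE)+D\log(eg'DA)\bigr).
\]
\end{coro}

\subsection{Comments}
\begin{enumerate}
\item[1)] Corollary \ref{c:dep} contains \cite[th\'eor\`eme 2.1]{Ga}. In the
notation used there, take $E=\mathfrak e$, $A_j=D\log a_j$ and $B=b$. Then $t'=s$,
$g'=1$, $\fa_0\le2\fa$ and $\omega_j\le n(1+D\log a_j/\log\mathfrak e)$. The last
factor of our bound is at most
$5(\log b+\fa\log\mathfrak e+D\log\log\mathfrak e)$. So $(4n)^{91n^2}$ may be
replaced by
\[
2^{70}n^6(2^{25}\,n\log9s)^{n/s},
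\]
and the factor $n$ inside the parentheses may be omitted if $\mathfrak e=e$.
Moreover $\fa_0$, unlike $\fa$, does not depend on the $a_j$.

\item[2)] At a finite place, \cite{Ga} requires $\alpha_j=e^{u_j}$ with
$|u_j|\le r_p^2/E$ for $j\in I$. Here $|u_j|\le r_p/E$ already gives $g=1$, and
arbitrary units only cost the factor $g$ in $\Omega$. For instance, at an
unramified place above $p\ge5$ one can take $E=pr_p$, and $g$ is then less than
the size of the residue field.

\item[3)] For $t=n$ the dependence of \eqref{e:prod} on the $A_j$ is optimal in
the rational case. Take multiplicatively independent numbers $\alpha_j=1+1/N_j$,
with $\Lambda_j=u_j$ and $B=E=e$. For fixed $n$, both sides have the order of
$\prod\log N_j$ when the integers $N_j$ tend to infinity. On the other hand, the
numerical constants have not been optimised. For one form in the rational case,
those of \cite{Ma,Yu} are much smaller.

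\item[4)] One would like \eqref{e:prod} to hold with $c^n$ in place of
$(2^{25}\log 9t)^n$, and with $\fb=\log(BE)$ in all cases. I prove neither in full.
Up to the values of the constants and of the exponent of $n$, the first follows
from \eqref{e:prod} when $t$ is bounded and when $t\gg n\log\log n/\log n$. The
second, applied to $\log(a/b)+i\cdot i\pi$, would show that $e^\pi$ is not a
Liouville number, which as far as I know is open.
\end{enumerate}

The proof of Theorem \ref{t:main} is in \S\ref{s:proof}. We first collect some
interpolation lemmas and prove the rank estimate.

\section{Elements of interpolation theory}

\subsection{Isolated zeros of Laurent polynomials}

\begin{lemm}\label{l:toric}
Let $P\subset\R^d$ be a $d$-dimensional polytope with integral vertices. Let
$f_1,\dots,f_d$ be complex Laurent polynomials with exponents in $P$, and let
$\Xi\subset(\C^\times)^d$ be a non-empty finite set of isolated common zeros. For
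$N\ge1$, the Laurent polynomials with exponents in $(N+d)P$ map onto
$\bigoplus_{\xi\in\Xi}\cO_\xi/(f_1,\dots,f_d)^N$.
\end{lemm}

\begin{proof}
Let $X$ be a smooth projective toric variety whose fan refines the normal fan of
$P$. Then $P$ defines a nef and big divisor $\mathsf A$, and $H^0(X,j\mathsf A)$ is
the space of Laurent polynomials with exponents in $jP$. The $f_h$ generate
$\cO(\mathsf A)\otimes\mathfrak c$ for a non-zero ideal sheaf $\mathfrak c$. The
multiplier ideal $\mathcal J(\mathfrak c^j)$ is trivial away from the zeros of
$\mathfrak c$. For $j\ge d$, the theorems of Nadel and of Skoda
\cite[\S9.4 and Theorem 9.6.21]{Laz} state that
\[
H^1\bigl(X,\cO(K_X+(j+1)\mathsf A)\otimes\mathcal J(\mathfrak c^j)\bigr)=0,
\qquad \mathcal J(\mathfrak c^j)\subset\mathfrak c^{\,j-d+1}.
\]
Take $j=N+d-1$. As the points of $\Xi$ are isolated zeros,
$\bigoplus_\xi\cO_\xi/\mathcal J(\mathfrak c^j)_\xi$ is a direct summand of
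$\cO_X/\mathcal J(\mathfrak c^j)$. Hence $H^0(K_X+(N+d)\mathsf A)$ maps onto it, and
so onto $\bigoplus_\xi\cO_\xi/\mathfrak c_\xi^N$. Finally $-K_X$ is the toric
boundary, so $H^0(K_X+(N+d)\mathsf A)\subset H^0((N+d)\mathsf A)$.
\end{proof}

\subsection{Colength of a power of an ideal}
Let $\cO$ be a commutative $\C$-algebra with ideals
$\cO=\fm_0\supset\fm_1\supset\cdots$ of finite codimension such that
$\fm_a\fm_b\subset\fm_{a+b}$. Let $1\le t\le n$ and $\eta\ge1$ be integers, and put
\begin{equation}\label{e:xN}
x=e^{-1/(n\eta)},\qquad N=n+\lfloor2n\log2t\rfloor .
\end{equation}
For an ideal $\mathfrak J$ put
$\Phi(\mathfrak J)=\sum_{T\ge1}x^T\dim\cO/(\mathfrak J+\fm_T)$. We assume that
$0<\Phi(0)<\infty$.

\begin{lemm}\label{l:gibbs}
If $f_h\in\fm_{h\eta}$ for $1\le h\le n+1$, then
$\Phi\bigl((f_1,\dots,f_{n+1})^N\bigr)\ge\frac12e^{-\pi^2n/(6t)}\,\Phi(0)$.
\end{lemm}

\begin{proof}
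Order the $\kappa\in\N^{n+1}$ first by their length $|\kappa|$, then
lexicographically. Let $\mathfrak J_\kappa$ (resp.\ $\mathfrak J^+_\kappa$) be the
ideal generated by the monomials $f^{\kappa'}$ with $\kappa'\ge\kappa$ (resp.\
$\kappa'>\kappa$). The module
$M_{\kappa,T}=(\mathfrak J_\kappa+\fm_T)/(\mathfrak J_\kappa^++\fm_T)$ is generated by
$f^\kappa$, and it is zero if $|\kappa|\ge T$. Therefore
\[
\mathbf P(\kappa)=\Phi(0)^{-1}\sum_{T\ge1}x^T\dim M_{\kappa,T}
\]
is a probability measure on $\N^{n+1}$. The ratio to be bounded below is
$\mathbf P(|\kappa|<N)$.

Let $e_h$ be the $h$-th unit vector. The module $M_{\kappa+e_h,T}$ is zero if
$T\le h\eta$. Otherwise it is the image of $M_{\kappa,T-h\eta}$ under
multiplication by $f_h$. Hence $\mathbf P(\kappa+e_h)\le e^{-h/n}\mathbf P(\kappa)$.
For any event $\mathcal E$ that does not involve $\kappa_h$, it follows that
\begin{equation}\label{e:geom}
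\mathbf P(\mathcal E\cap\{\kappa_h\ge a\})\le e^{-ah/n}\,\mathbf P(\mathcal E)\qquad(a\in\N).
\end{equation}
Put $h_0=\lfloor n/t\rfloor$ and $\mathcal E=\{\kappa_1,\dots,\kappa_{h_0}<t\}$.
Repeated use of \eqref{e:geom} gives
\[
\mathbf P(\mathcal E)\ge\prod_{h\le h_0}(1-e^{-ht/n})
\ge\exp\Bigl(\frac nt\int_0^\infty\log(1-e^{-y})\,dy\Bigr)=e^{-\pi^2n/(6t)}.
\]
For $h>h_0$, the mean of $\kappa_h$ conditional on $\mathcal E$ is at most
$\sum_{a\ge1}e^{-ah/n}\le n/h$. So the conditional mean of $\sum_{h>h_0}\kappa_h$ is
at most $n\log((n+1)/h_0)\le n\log2t$. By Markov's inequality this sum is at most
$2n\log 2t$ with conditional probability at least $1/2$. Since
$\sum_{h\le h_0}\kappa_h<n$ on $\mathcal E$, the lemma follows.
\end{proof}

\subsection{Hermite's formula}
Let $\mu,S\ge1$ be integers and let $R>1$. If $p=\infty$ and $f$ is entire, let
$\|f\|$ be the maximum of $|f|$ on $|z|\le64SR$. If $p<\infty$ and
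$f=\sum a_iz^i\in\C_p[[z]]$, put $\|f\|=\sup|a_i|R^i$, assumed finite. In both
cases $|f^{(j)}(s)/j!|\le\|f\|$ for $s=1,\dots,S$.

\begin{lemm}\label{l:hermite}
For each integer $s'$ with $S<s'\le32S$ there are rational numbers $c_{s,j}$ such
that $\sum|c_{s,j}|\le e^{69\mu S}$ and, for every $f$,
\[
\Bigl|f(s')-\sum_{s=1}^S\sum_{j=0}^{\mu-1}c_{s,j}\frac{f^{(j)}(s)}{j!}\Bigr|\le2R^{-\mu S}\|f\|.
\]
\end{lemm}

\begin{proof}
Put $M=\mu S$. We take for the double sum the value at $s'$ of the polynomial of
degree $<M$ that agrees with $f$ to order $\mu$ at $1,\dots,S$. By partial
fractions, $c_{s,j}$ is the coefficient of $X^{\mu-1-j}$ in
\[
l_s^\mu(s'-s)^{\mu-1}\Bigl(1-\frac X{s'-s}\Bigr)^{-1}\prod_{i\ne s}\Bigl(1+\frac X{s-i}\Bigr)^{-\mu},
\qquad l_s=\prod_{i\ne s}\frac{s'-i}{s-i}=\pm\binom{s'-1}{s-1}\binom{s'-s-1}{S-s},
\]
where $1\le i\le S$. If $p<\infty$, this gives $|c_{s,j}|\le s'^\mu$. If $p=\infty$,
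comparison with $(1-X)^{-M}$ gives $|c_{s,j}|\le(4^{s'}s')^\mu4^M$. In both cases
$|c_{s,j}|\le2^{98M}$, and $M2^{98M}\le e^{69M}$.

For $f=z^i$ the error is $0$ if $i<M$. Otherwise it is $\prod_s(s'-s)^\mu$ times
the complete symmetric polynomial of degree $i-M$ in $s'$ and the $M$ nodes. This
is an integer of modulus at most $\binom iM(32S)^i$, which settles the case
$p<\infty$. If $p=\infty$, Cauchy's inequalities bound the error by
$\|f\|\sum_i\binom iM(2R)^{-i}=2R(2R-1)^{-M-1}\|f\|\le2R^{-M}\|f\|$.
\end{proof}

\subsection{Fel'dman polynomials}
Let $H\ge1$ be an integer and let $\nu_H=\operatorname{lcm}(1,\dots,H)$, so that
$\nu_H\le3^H$ by \cite{Ha}. For $\ell=aH+b$ with $0\le b<H$, put
$\Delta_\ell(z)=\binom zH^a\binom zb$. This polynomial has degree $\ell$ (compare
\cite[Chapter 9]{Wa}).

\begin{lemm}\label{l:feldman}
Let $j\ge0$.
\begin{enumerate}
\item[(i)] For $s\in\Z$, the number $\nu_H^j\Delta_\ell^{(j)}(s)/j!$ is an integer.
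\item[(ii)] If $z\in\C$, $R\ge1$, $\varepsilon>0$ and $|z|+1\le RX$, then
$|\Delta_\ell^{(j)}(z)/j!|\le R^\ell(1+1/\varepsilon)^\ell e^{\varepsilon X(1+\ell/H)}$.
\item[(iii)] For $p<\infty$, the coefficients of $\Delta_\ell^{(j)}/j!$ have $p$-adic
absolute value at most $2^\ell$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $1\le i\le H$ we have
$\binom{\nu_HZ}{i}=\frac{\nu_HZ}i\prod_{0<m<i}(\frac{\nu_HZ}m-1)\in\Z[Z]$. By
Vandermonde's identity $\Delta_\ell(s+\nu_HZ)\in\Z[Z]$, which is (i). If
$|\zeta|\le RX$, then
\begin{equation}\label{e:binom}
\Bigl|\binom\zeta b\Bigr|\le R^b\binom{X+b-1}b\le R^b(1+1/\varepsilon)^b(1+\varepsilon)^X\qquad(b\in\N),
\end{equation}
as one sees by expanding $(1-y)^{-X}$ at $y=\varepsilon/(1+\varepsilon)$. Cauchy's
inequality on a circle of radius $1$ gives (ii). Part (iii) follows from
$|b!|\ge r_p^b\ge2^{-b}$.
\end{proof}

\section{A rank estimate}\label{s:rank}

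\subsection{}
In this section we work over $\C$. Let $G=\C\times(\C^\times)^n$, written
additively, with coordinates $(z,y_1,\dots,y_n)$, and let
$\gamma=(1,\alpha_1,\dots,\alpha_n)\in G$. Fix a basis $v_0,\dots,v_n$ of $\C^{n+1}$
and positive integers $w_0,\dots,w_n$. Put
\[
\partial_i=v_{i,0}\frac\partial{\partial z}+\sum_{j=1}^nv_{i,j}\,y_j\frac\partial{\partial y_j},\qquad
v_i\cdot\lambda=\sum_{j=1}^nv_{i,j}\lambda_j,\qquad w(\tau)=\sum_{i=0}^nw_i\tau_i .
\]
Let $\cD_T$ be the span of the operators $\partial^\tau$ with $w(\tau)<T$. The
\emph{order} of a function $F$ at a point is the least $w(\tau)$ such that
$\partial^\tau F$ does not vanish there. The order of a product is the sum of the
orders.

For $L_0\ge0$ and a finite set $\cL\subset\Z^n$, let $V(L_0,\cL)$ be the span of
the monomials $z^\ell y^\lambda$ with $0\le\ell\le L_0$ and $\lambda\in\cL$. For such
a space $V$, let $\rk_V(S,T)$ be the rank of the family of linear forms
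\[
F\longmapsto(\delta F)(s\gamma)\qquad(\delta\in\cD_T,\ 1\le s\le S)
\]
on $V$. The next proposition starts from a single polynomial with many zeros. It
produces a space $V$ for which, on average over $T$, this rank is within a factor
$e^{O(n/t)}$ of a trivial upper bound.

\begin{prop}\label{p:rank}
Let $1\le t\le n$ and $S,\eta\ge1$ be integers. Put $N_0=2n\log9t$ and
$x=e^{-1/(n\eta)}$. Let $L_0\ge0$, let $\Gamma$ be a subgroup of $\Z^n$, and let
$\cK\subset[-\eta/2,\eta/2]^n$ be a convex set containing $0$. Assume the following.
\begin{enumerate}
\item[(a)] The $\lambda\in\Z^n$ such that $\alpha^\lambda$ is a root of unity form a
group of rank at most $1$. If $\lambda\ne0$ and $\alpha^{s\lambda}=1$ for some
$1\le s<S$, there is an $i$ with $v_i\cdot\lambda\ne0$ and $w_i\le\max_j|\lambda_j|$.
\item[(b)] Some non-zero element of $V(L_0,\Gamma\cap\cK)$ has order $>(n+1)\eta$ at
$s\gamma$ for $1\le s\le(n+2)S$.
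\end{enumerate}
Then there are a non-zero space $V=V(L_0',\cL)$, with $L_0'\le N_0L_0$ and
$\cL\subset\Gamma\cap N_0\cK$, and a set $\mathcal B\subset\{0,\dots,n\}$ with the
following property. If $\chi(T)$ is the number of $\tau\in\N^{\mathcal B}$ with
$w(\tau)<T$, then
\begin{gather}
\rk_V(S',T)\le S'\chi(T)\qquad\text{for all }S',T\ge1,\label{e:up}\\
\sum_{T\ge1}x^T\rk_V(S,T)\ge\frac S2\,e^{-\pi^2n/(6t)}\sum_{T\ge1}x^T\chi(T).\label{e:low}
\end{gather}
\end{prop}

Controlling base loci by the derivatives of one section is a classical idea, in
zero estimates and in \cite{EKL}. Vanishing theorems were applied to
interpolation on algebraic groups by Fischler \& Nakamaye \cite{FN}. The
valuation used in the second step below is of the kind used by Bieri \& Groves
\cite{BG}.

\subsection{Proof of Proposition \ref{p:rank}}

\subsubsection*{First step: a minimal polynomial}
For $F\ne0$, let $M(F)$ be the group generated by the differences of the exponents
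$\lambda$ that occur in $F$. Put $\epsilon(F)=1$ if $F$ depends on $z$ and
$\epsilon(F)=0$ if not, and put $d(F)=\epsilon(F)+\rk M(F)$. Call a non-zero
$F\in V(L_0,\Gamma\cap\cK)$ \emph{$d$-singular} if $d(F)\le d$ and $F$ has order
$>d\eta$ at $s\gamma$ for $1\le s\le(d+1)S$.

By (b) there is an $(n+1)$-singular polynomial. Choose a $d$-singular one, $F_0$,
with $d$ minimal. Then $d(F_0)=d$, and $d\ge1$ because $y^\lambda$ has no zeros.
Write $M=M(F_0)$ and $\epsilon=\epsilon(F_0)$. Choose an exponent $\lambda_0$ that
occurs in $F_0$, and put $F=y^{-\lambda_0}F_0$. This is a function on the
$d$-dimensional quotient $G'=\C^\epsilon\times\Hom(M,\C^\times)$ of $G$.

For $1\le h\le d$, let $\mathcal F_h$ be the span of the functions
\[
(\partial^\tau F)(\,\cdot+s\gamma)\qquad(w(\tau)\le(d-h)\eta,\ 1\le s\le dS).
\]
Its elements have order $>h\eta$ at $\gamma,\dots,S\gamma$. Their exponents lie in
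the convex hull $P$ of the points $(\ell',\lambda)\in\Z^\epsilon\times M$ such that
$0\le\ell'\le\ell$ for some monomial $z^\ell y^\lambda$ of $F$. The polytope $P$ has
dimension $d$ and contains $0$.

\subsubsection*{Second step: the common zeros of $\mathcal F_h$ in $G'$ have dimension $<h$}
Suppose that they contain an irreducible variety $Z$ of dimension $h$. A basis of
$M$ provides coordinates on $G'$. Choose $h$ coordinates that are algebraically
independent on $Z$, including $z$ if $\epsilon=1$ and $z$ is not constant on $Z$.
The field of Hahn series $\C((X^\R))$ is algebraically closed. So we can embed
$\C(Z)$ in it, sending these coordinates to $X^{-\theta_1},\dots,X^{-\theta_h}$,
where the $\theta_i$ are positive and linearly independent over $\Q$. We obtain a
common zero $\xi$ of $\mathcal F_h$ over this field, with
\[
z(\xi)=z_0X^{-\theta},\qquad y^\lambda(\xi)=c(\lambda)X^{-\varphi(\lambda)}+\text{higher powers of }X .
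\]
Here $c:M\to\C^\times$ and $\varphi:M\to\R$ are homomorphisms. Either $\theta=0$ and
$z_0\in\C$, or $\theta>0$ and $z_0=1$. (If $\epsilon=0$, take $\theta=z_0=0$.)

Give $z^\ell y^\lambda$ the degree $\ell\theta+\varphi(\lambda)$. The image of this
homomorphism $\Z^\epsilon\times M\to\R$ contains $\theta_1,\dots,\theta_h$, so its
kernel has rank at most $d-h$. Let $\theta^*$ be the largest degree of a term of
$F$. Let $F^*$ be the sum of the terms of degree $\theta^*$, in which we put $z=1$
if $\theta>0$. When $\theta>0$ these terms have distinct exponents $\lambda$. So in
both cases $F^*\ne0$ and $d(F^*)\le d-h$.

Let $\xi^*\in G$ lift the point $(z_0,c)$. The coefficient of $X^{-\theta^*}$ in
$(\partial^\tau F)(\xi+s\gamma)$ is $(\partial^\tau F^*)(\xi^*+s\gamma)$. For
$\theta=0$ this holds because derivations and translations preserve each space
$\C[z]y^\lambda$. For $\theta>0$ one notes in addition that $\partial/\partial z$ and
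the shift of $z$ only contribute terms of smaller degree.

Hence $F^*$ has order $>(d-h)\eta$ at $\xi^*+s\gamma$ for $1\le s\le dS$. So
$y^{\lambda_0}F^*(\,\cdot+\xi^*)$ is $(d-h)$-singular, which contradicts the
minimality of $d$.

We can therefore choose successively $f_d\in\mathcal F_d,\dots,f_1\in\mathcal F_1$ so
that the common zeros of $f_h,\dots,f_d$ have dimension $<h$. In particular
$f_1,\dots,f_d$ have finitely many common zeros in $G'$.

\subsubsection*{Third step: the images $\xi_1,\dots,\xi_S$ of $\gamma,\dots,S\gamma$ in $G'$ are distinct}
Otherwise $\epsilon=0$ and, for some $1\le s<S$, we have $\alpha^{s\lambda}=1$ for
all $\lambda\in M$. By (a), $M=\Z\lambda$ has rank $1$. Up to a monomial, $F$ is a
polynomial in $y^\lambda$ of some degree $m$, and $m\max_j|\lambda_j|\le\eta$ by the
hypothesis on $\cK$. With $i$ as in (a), $\partial_iy^\lambda$ vanishes nowhere. So
each linear factor of this polynomial has order at most $w_i$, and $F$ has order
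at most $mw_i\le\eta$ at $\gamma$. This is a contradiction.

\subsubsection*{Fourth step: the ranks}
Let $N$ be as in \eqref{e:xN}, and put $N'=N+n+1$. We have $N'\le N_0$, since
$2\log(9/2)>3$. Take
\[
V=V\bigl(\epsilon N'L_0,\ (N'\lambda_0+M)\cap N'\cK\bigr).
\]
Multiplication by a monomial preserves orders, so $V$ has the same ranks as
$V'=y^{-N'\lambda_0}V$. The space $V'$ consists of functions on $G'$. It contains
all those with exponents in $(N+d)P$, because $(N+d)P\subset N'P$.

Run through the $v_i$ by increasing weight, and keep those whose image in
$\operatorname{Lie}G'$ is independent of the previous images. Let $\mathcal B$ be
the set of indices kept. On $G'$, each $\partial_i$ is a combination of the
$\partial_j$ with $j\in\mathcal B$ and $w_j\le w_i$. So the ideal
$\fm_T\subset\cO_{G',\xi_s}$ of functions of order $\ge T$ has codimension $\chi(T)$.
The same holds at the image of any multiple of $\gamma$, which proves
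\eqref{e:up}.

The points $\xi_s$ lie in the torus $(\C^\times)^\epsilon\times\Hom(M,\C^\times)$. By
Lemma \ref{l:toric},
\[
\rk_V(S,T)\ge\sum_{s=1}^S\dim\cO_{G',\xi_s}/\bigl((f_1,\dots,f_d)^N+\fm_T\bigr).
\]
Lemma \ref{l:gibbs}, with $f_h=0$ for $h>d$, now gives \eqref{e:low}. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Outline of the proof}\label{s:outline}
We give the direction dual to $\Lambda_i$ a weight proportional to
$\log(1/|\Lambda_i|)$. If \eqref{e:prod} fails, there are few derivatives of small
weight, and linear algebra gives the polynomial required by Proposition
\ref{p:rank}. Its height plays no role. We obtain a space $V$ whose rank grows
almost linearly with the number of points. A determinant argument shows, on the
contrary, that multiplying the number of points by $32$ at most doubles the rank,
at the price of a small loss of order. After about $n/t$ such steps the two
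estimates conflict.

The restriction to exponents $\lambda$ with $\lambda\cdot u$ exponentially small is
Matveev's idea \cite{Ma}; see \cite{Yu} for finite places. Interpolation
determinants are due to Laurent \cite{Lau}. Weighted orders go back to Roth, and
are used for logarithms in \cite{OA,Ch,CC}.

\subsection{Reductions}
Inequality \eqref{e:max} follows from \eqref{e:prod} by considering the smallest
factor. Theorem \ref{t:intro} follows from the case $p=\infty$, $E=e$, in which
$\omega_j=1+A_j$ and $\fa_0\le eD\log(eD)$.

Let us deduce Corollary \ref{c:dep}, by the same reduction as in \cite{Ga}. Let
$m\notin I$, and let $b$ generate the group of integer relations among the $u_j$,
$j\in I\cup\{m\}$. Then $\alpha^b$ is a root of unity. Put $M=\max|b_j|$ and
$Q=\lceil11nD^2A\rceil$. We claim that $M\le Q^n$.

If not, Dirichlet's theorem gives an integer $1\le q<M$ and an integer vector
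$\lambda$ with $|\lambda_j-qb_j/M|\le1/Q$ for all $j\in I\cup\{m\}$. Where $|b_j|=M$
we have $|\lambda_j|=q$. So $\lambda\notin\Z b$, and $\lambda\cdot u\ne0$. Also
\[
Dh(\alpha^\lambda)=M^{-1}Dh(\alpha^{M\lambda-qb})\le nA/Q\le1/(11D^2).
\]
An element of $k^\times$ of height at most $1/(11D^3)$ is a root of unity
\cite[Theorem 3.16]{Wa}, and its order is at most $2D^2$. As $\lambda\cdot u\ne0$,
this forces $p=\infty$ and $|\lambda\cdot u|\ge\pi/D^2$. But
$|\lambda\cdot u|\le nA/Q$. The claim follows.

So the coordinates of $u_m$ in the basis $(u_j)_{j\in I}$ have height at most
$n\log Q\le3n^2\log(eDA)$. For the rewritten forms, $\log B$ may thus be replaced by
$4n^3(\log B+D\log(eDA))$. Since $\log\Omega'\le2n\log(eg'DA)$, the new $\fb$ is at
most $6n^3(\log(BE)+D\log(eg'DA))$. We keep $t'$ forms with independent linear
parts and apply \eqref{e:max}.

It remains to prove \eqref{e:prod}. We use the convention $\log(1/0)=+\infty$, so
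that this also proves $\Lambda_i\ne0$.

\subsection{Preparations}
Renumber the $u_j$ so that $\det(\beta_{i,j})_{1\le i,j\le t}\ne0$. Let
$v_0,\dots,v_n$ be the basis of $k^{n+1}$ dual to the linear forms
\[
x_0,\qquad \sum_{j=0}^n\beta_{i,j}x_j\quad(1\le i\le t),\qquad x_{t+1},\dots,x_n .
\]
Then $v_{0,0}=1$, and $v_{i,0}=0$ for $i\ge1$. Put $\Lambda_0=1$, and $\Lambda_i=u_i$
for $i>t$. We have $(1,u)=\sum_{i=0}^n\Lambda_iv_i$.

By Cramer's rule, the coordinates of the projective point $(1:(v_{i,j}))$ are
proportional to numbers each of which is $0$, $\pm1$ or, up to sign, a minor of
$(\beta_{i,j})$. Hence
\[
\sum_\sigma\log\max_{i,j}\{1,|\sigma v_{i,j}|\}\le D\log t!+t(n+1)\log B\le2n^2\log B .
\]
In the rational case $v_0=(1,0,\dots,0)$, and we let $q$ be the least common
denominator of the $v_{i,j}$. Otherwise we put $q=1$. In both cases, with
$m_\sigma=\max_{i,j}\{1,|\sigma(qv_{i,j})|\}$,
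\begin{equation}\label{e:m}
\sum_\sigma\log m_\sigma\le2n^2\log B,\qquad |v_{i,j}|\le B^{2n^2}.
\end{equation}
We write $m$ for the number $m_\sigma$ attached to the inclusion $k\subset\C_p$.

Put $D_0=1$ if $p=\infty$. If $p<\infty$, let $D_0$ be the degree over $\Q_p$ of
the closure $\hat k$ of $k$. Put $R=e^{\rho/D_0}$. For $L>0$, let $\cK(L)$ be the set
of $\lambda\in\R^n$ with $|\lambda_j|\le L/\omega_j$ for all $j$ and, if $p=\infty$,
with $|\lambda\cdot u|\le L\rho/R$. Put $\Gamma=\Z^n$ if $p=\infty$, and
$\Gamma=\{\lambda\in\Z^n:|\alpha^\lambda-1|\le r_p/R\}$ otherwise. In the latter case,
every $\lambda\in\Gamma$ satisfies $|\lambda\cdot u|\le r_p/R$ and
$\alpha^\lambda=e^{\lambda\cdot u}$.

\begin{lemm}\label{l:slab}
The set $\Gamma\cap\cK(L)$ has at least $L^n/(ge^{2n}\omega_1\cdots\omega_n)$ elements.
Each of them satisfies $Dh(\alpha^\lambda)\le L\rho$.
\end{lemm}

\begin{proof}
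The second assertion follows from $\sum A_j/\omega_j\le\rho$. For the first,
consider the integer points with $0\le\lambda_j\le L/\omega_j$. It suffices to divide
them into at most $ge^{2n}$ classes, so that differences within a class lie in
$\Gamma\cap\cK(L)$.

Let $p=\infty$. The set of values $\lambda\cdot u$ has diameter at most $L\rho/E$. If
$\rho=\log E$, one class suffices. If $\rho=n$, enclose this set in a square of side
$L\rho/e$. Cut the square into $\lceil\sqrt2e^{n-1}\rceil^2\le e^{2n}$ equal squares.
Each has diameter at most $L\rho/R$.

Let $p<\infty$. We show that $[\Z^n:\Gamma]\le ge^{2n}$. This is clear if $R\le E$.
If $R>E$, then $\rho=n$. Let $\vartheta$ be the absolute value of a uniformiser of
$\hat k$, so that the residue field has $\vartheta^{-D_0}$ elements. Let $a\ge1$ be
minimal with $\vartheta^a\le r_p/R$. In the group of principal units of $\hat k$,
the subgroup $|y-1|\le r_p/R$ has index
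$\vartheta^{-(a-1)D_0}\le(R/r_p)^{D_0}\le R^{2D_0}=e^{2n}$. So its index in the
subgroup $|y-1|\le r_p/E$ is at most $e^{2n}$.
\end{proof}

\subsection{Choice of parameters}
Put
\begin{gather*}
\Theta=2^{36}(2^{20}\log9t)^n\Omega,\qquad \eta=2n\lceil\Theta\rceil,\qquad
\mu=n\eta/2,\qquad T_0=26n\mu,\\
J=\lceil n/t\rceil+1,\qquad S_0=\lceil2^{14}n^3\fb/\rho\rceil,\qquad
S_1=32^JS_0,\qquad Y=3S_1\rho,\\
L=2^{-8}\mu,\qquad L_0=\frac{\mu S_0}{2^{21}n\fa_0},\qquad N_0=2n\log9t .
\end{gather*}
These definitions give
\begin{equation}\label{e:par}
2Y\le2^{27}32^{n/t}n^3\fb,\qquad n^2B^{2n^2}\le e^{S_0\rho},\qquad
\log T_0\le44n^2+\log\Omega .
\end{equation}
For the first inequality use $S_0\rho\le(2^{14}+1)n^3\fb$, and for the last use
$T_0\le27n^3\Theta$.

\emph{From now on we suppose that \eqref{e:prod} is false.} By \eqref{e:par}, the
product of the $t$ numbers $\max\{1,\log(1/|\Lambda_i|)/(2Y)\}$ then exceeds $\Theta$.
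For $1\le i\le t$ put
\[
w_i=\min\bigl\{\lceil\Theta\rceil,\ \max\{1,\lfloor Y^{-1}\log(1/|\Lambda_i|)\rfloor\}\bigr\}.
\]
Put $w_i=1$ for $i=0$ and for $i>t$, and let $\mathcal I=\{i:w_i\ge2\}$. Then
\begin{equation}\label{e:w}
\prod_{i=0}^nw_i\ge\Theta,\qquad\sum_{i=0}^nw_i\le\eta,\qquad
|\Lambda_i|\le e^{-w_iY}\quad(i\in\mathcal I).
\end{equation}
We use the notation of \S\ref{s:rank} with these $v_i$ and $w_i$. The numbers
$\rk_V(S,T)$ are ranks of matrices with entries in $k$. They may be computed in
$\C_p$, or in $\C$ through any embedding.

\subsection{Construction of an auxiliary space}\label{s:aux}
We apply Proposition \ref{p:rank} with $S_1$, $L_0/N_0$ and $\cK(L/N_0)$ in place
of $S$, $L_0$ and $\cK$. Note that $L/N_0=\eta/(2^{10}\log9t)\le\eta/2$.

Let us check (a). The map $\lambda\mapsto\lambda\cdot u$ is injective on $\Z^n$. If
$\alpha^\lambda$ is a root of unity, then $\lambda\cdot u=0$ for $p<\infty$, and
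$\lambda\cdot u\in2\pi i\Q$ for $p=\infty$. This gives the first condition, and shows
that the second only concerns $p=\infty$. Let $\lambda\ne0$ with
$\alpha^{s\lambda}=1$ and $1\le s<S_1$. Then $|\lambda\cdot u|\ge2\pi/S_1$. Suppose that
every $i$ with $v_i\cdot\lambda\ne0$ has $w_i>\max_j|\lambda_j|$. All these $i$ lie in
$\mathcal I$, and we reach the contradiction
\[
|\lambda\cdot u|\le\sum_{i\in\mathcal I}e^{-w_iY}\,nw_iB^{2n^2}\le n^2B^{2n^2}e^{-Y}<1/S_1 .
\]

Condition (b) is a homogeneous linear system. By Lemma \ref{l:slab}, the number
of unknowns exceeds
\[
\frac{\eta^{n+1}S_0}{2^{23}n\log(9t)\,(2^{10}e^2\log9t)^n\,\Omega}.
\]
The cubes $\tau+[0,1)^{n+1}$ with $w(\tau)\le(n+1)\eta$ lie in the simplex
$w(\tau)\le(n+2)\eta$. By \eqref{e:w}, its volume is at most
$e^{n+2}\eta^{n+1}/\Theta$. There are at most $(n+2)32^{n+1}S_0$ points. So the ratio
of the number of equations to the number of unknowns is at most
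\[
2^{-8}e^2\,n(n+2)\log(9n)\,(e^3/32)^n<1/2,
\]
the maximum being attained at $n=4$. Thus (b) holds.

We fix the space $V=V(L_0',\cL)$ and the function $\chi$ given by the proposition.
Thus $L_0'\le L_0$ and $\cL\subset\Gamma\cap\cK(L)$.

\subsection{General estimates}
In this subsection and the next, $S$ is an integer with $S_0\le S\le S_1/32$. Put
\[
U=\mu S\rho,\qquad H=\Bigl\lfloor\frac{S\rho}{2^9nD}\Bigr\rfloor\ge\frac{S\rho}{2^{10}nD}.
\]
The functions $\phi=\Delta_\ell(z)y^\lambda$, with $\ell\le L_0'$ and $\lambda\in\cL$,
form a basis of $V$. The operators
\[
\delta_\tau=\frac{\partial_0^{\tau_0}}{\tau_0!}\prod_{i=1}^n\binom{q\partial_i}{\tau_i}\qquad(w(\tau)<T)
\]
form a basis of $\cD_T$. We have $\delta_\tau\phi=Q(z)y^\lambda$, where
\begin{equation}\label{e:Q}
Q=\prod_{i=1}^n\binom{qv_i\cdot\lambda}{\tau_i}\;
\sum_{j=0}^{\tau_0}\frac{(v_0\cdot\lambda)^{\tau_0-j}}{(\tau_0-j)!}\,\frac{\Delta_\ell^{(j)}}{j!}\in k[z].
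\end{equation}
We estimate $Q$ for $w(\tau)<T_0$.

\subsubsection{Archimedean estimates}
Let $\sigma$ be a complex embedding. Then $|\sigma(qv_i\cdot\lambda)|\le m_\sigma nL$.
By \eqref{e:binom} with $\varepsilon=1$, the $i$-th binomial factor in \eqref{e:Q} is
at most $(2m_\sigma)^{\tau_i}2^{nL}$. The moduli of the coefficients of the
$\Delta_\ell^{(j)}/j!$ in the sum add up to at most $m_\sigma^{\tau_0}e^{nL}$. We apply
Lemma \ref{l:feldman}(ii) with $X=65S$ and $\varepsilon=\rho/D$. For every $R'\ge1$
this gives
\begin{equation}\label{e:arch}
|(\sigma Q)(z)|\le C\,m_\sigma^{T_0}R'^{L_0}\qquad(|z|\le64SR'),
\end{equation}
where
\[
\log C=T_0+n^2\mu+L_0\log(1+D/\rho)+65S\rho/D+2^{17}nL_0 .
\]

\subsubsection{Ultrametric estimates}
Put $\mathsf d=\nu_H^{T_0}$ in the rational case, and $\mathsf d=\nu_H^{T_0}T_0!$
otherwise. Let $s\in\Z$. By Lemma \ref{l:feldman}(i), $\mathsf dQ(s)$ is an integer
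in the rational case. Otherwise it is a polynomial of degree at most $T_0$ in the
$v_{i,j}$, with integer coefficients. So for every ultrametric $\sigma$,
\begin{equation}\label{e:ultra}
|\sigma Q(s)|\le|\sigma\mathsf d|^{-1}m_\sigma^{T_0}.
\end{equation}
If $p<\infty$, Lemma \ref{l:feldman}(iii) also gives, for the norm of Lemma
\ref{l:hermite},
\begin{equation}\label{e:gauss}
\|Q\|\le(2m)^{T_0}(2R)^{L_0}.
\end{equation}

\subsection{Extrapolation of the rank}
Let $T\ge1$ be an integer with $T+2\mu\le T_0$.

\begin{lemm}\label{l:extra}
Let $w(\tau)<T$ and $S<s'\le32S$. There is a $\C_p$-linear combination $\Psi$ of the
forms $F\mapsto(\delta F)(s\gamma)$, with $\delta\in\cD_{T+2\mu}$ and $1\le s\le S$,
such that every basis element $\phi$ satisfies
\[
|(\delta_\tau\phi)(s'\gamma)-\Psi(\phi)|\le m^{T_0}e^{T_0+L_0}R^{L_0-\mu S}\times
\begin{cases}Ce^{U/4}&\text{if }p=\infty,\\1&\text{if }p<\infty.\end{cases}
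\]
\end{lemm}

\begin{proof}
Put $\tilde\partial=\sum_{i\notin\mathcal I}\Lambda_i\partial_i$. This involves only
derivations of weight $1$. For an integer $a$ with $0\le a\le32S$, put
\[
\mathcal E_a=\sum_{\kappa\in\N^{\mathcal I},\ w(\kappa)<\mu}\ \prod_{i\in\mathcal I}
\frac{(a\Lambda_i\partial_i)^{\kappa_i}}{\kappa_i!}\in\cD_\mu .
\]
With the coefficients of Lemma \ref{l:hermite}, define
\[
\Psi(F)=\sum_{s=1}^S\sum_{j=0}^{\mu-1}\frac{c_{s,j}}{j!}\,
(\mathcal E_{s'-s}\,\tilde\partial^j\delta_\tau F)(s\gamma).
\]
The operators that occur here lie in $\cD_{T+2\mu}$.

Fix $\phi=\Delta_\ell y^\lambda$. Put $\theta_i=\Lambda_i\,v_i\cdot\lambda$,
$\theta=\sum_{i\in\mathcal I}\theta_i$ and $\varepsilon=e^{-80S\rho}$. We have
$Y\ge96S\rho$. By \eqref{e:m}, \eqref{e:par} and \eqref{e:w}, for $i\in\mathcal I$,
\begin{equation}\label{e:theta}
|a\theta_i|\le\varepsilon^{w_i}\mu/n\quad\text{if }p=\infty,\qquad
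|a\theta_i|\le\varepsilon^{w_i}/2\quad\text{if }p<\infty .
\end{equation}
On $\C_p[z]y^\lambda$, the operator $\Lambda_i\partial_i$ with $i\in\mathcal I$ is
multiplication by $\theta_i$. So $\mathcal E_a$ is multiplication by a truncation
$e_a$ of the series $\prod_{i\in\mathcal I}e^{a\theta_i}$. In both cases
\eqref{e:theta} gives
\[
|e^{a\theta}|\le e^\mu,\qquad|e^{a\theta}-e_a|\le e^\mu\varepsilon^\mu=e^{\mu-80U}.
\]

Let $f(z)=Q(z)e^{(\lambda\cdot u-\theta)z}$. Since
$\tilde\partial(Qy^\lambda)=(Q'+(\lambda\cdot u-\theta)Q)y^\lambda$, we have
$(\tilde\partial^j\delta_\tau\phi)(s\gamma)=f^{(j)}(s)e^{s\theta}$. The difference to be
estimated is therefore
\[
e^{s'\theta}\Bigl(f(s')-\sum_{s,j}c_{s,j}\frac{f^{(j)}(s)}{j!}\Bigr)
+\sum_{s,j}c_{s,j}\frac{f^{(j)}(s)}{j!}\,e^{s\theta}\bigl(e^{(s'-s)\theta}-e_{s'-s}\bigr).
\]
By Lemma \ref{l:hermite} and the inequality $R^{\mu S}\le e^U$, its absolute value
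is at most
\[
\bigl(2e^\mu R^{-\mu S}+e^{69\mu S+2\mu-80U}\bigr)\|f\|\le3e^\mu R^{-\mu S}\|f\| .
\]
If $p=\infty$, then $64SR|\lambda\cdot u|\le64SL\rho=U/4$ and
$64SR|\theta|\le2R\varepsilon\mu\le\mu$. So \eqref{e:arch} gives
$\|f\|\le Cm^{T_0}R^{L_0}e^{U/4+\mu}$. If $p<\infty$, then
$|\lambda\cdot u-\theta|\le r_p/R$. So $\|f\|\le\|Q\|$, and \eqref{e:gauss} applies. We
conclude with $3e^{2\mu}2^{T_0}\le e^{T_0}$.
\end{proof}

\begin{prop}\label{p:extra}
We have $\rk_V(32S,T)\le2\rk_V(S,T+2\mu)$.
\end{prop}

\begin{proof}
Put $r=\rk_V(S,T+2\mu)\ge1$, and suppose that the inequality fails. Among the forms
$F\mapsto(\delta_\tau F)(s\gamma)$, choose $r$ independent ones with $s\le S$ and
$w(\tau)<T+2\mu$. We can add $r$ more, with $S<s\le32S$ and $w(\tau)<T$, so that all
$2r$ are independent. On $2r$ suitable basis elements $\phi$ they have a non-zero
determinant $\Delta\in k$.

By \eqref{e:arch} and \eqref{e:ultra}, the entries in the column of
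$\Delta_\ell y^\lambda$ have absolute value at $\sigma$ at most
\[
m_\sigma^{T_0}\max\{1,|\sigma\alpha^\lambda|\}^{32S}\times
\begin{cases}C&\text{if $\sigma$ is complex},\\|\sigma\mathsf d|^{-1}&\text{otherwise}.\end{cases}
\]
So $|\sigma\Delta|$ is at most the product of these $2r$ bounds, multiplied by
$(2r)^{2r}$ if $\sigma$ is complex.

In $\C_p$, subtract from each of the last $r$ rows the corresponding form $\Psi$,
which is a combination of the first $r$ rows. By Lemma \ref{l:extra}, the bound
for $|\Delta|$ may be multiplied by $(e^{T_0+L_0}R^{L_0-\mu S})^r$, at the cost of a
factor $e^{rU/4}$ if $p=\infty$. This improvement holds at $D_0$ embeddings, which
induce the same absolute value on $k$. Recall that $R^{D_0}=e^\rho$. The product
formula, \eqref{e:m} and Lemma \ref{l:slab} give, after division by $r$,
\[
U\le\frac U4+\rho L_0+D(T_0+L_0)+2D\log(2rC\mathsf d)+4n^2T_0\log B+64SL\rho .
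\]

We have $r\le S2^{T_0+n}$ and $\log S\le S\rho/D+\log(D/\rho)$. Since
$D/\rho\le\fa_0\le\mu$, it follows that $\log2r\le T_0+S\rho/D+\mu$. The right-hand
side is therefore at most the sum of the following terms:
\begin{align*}
U/4+64SL\rho&=0.5\,U,\\
2DT_0\log\nu_H\le52n\mu DH\log3&\le0.112\,U,\\
L_0\bigl(\rho+D+2D\log(1+D/\rho)+2^{18}nD\bigr)\le(2^{18}+3)n\fa_0\rho L_0&\le0.126\,U,\\
132S\rho&\le0.001\,U,\\
D(5T_0+2\mu+2n^2\mu)+4n^2T_0\log B\le238n^3\mu\fb&\le0.015\,U,\\
2DT_0\log T_0\le2288n^3\mu\fb&\le0.14\,U .
\end{align*}
The last line comes from the factor $T_0!$ in $\mathsf d$ and uses \eqref{e:par}. It
is absent in the rational case, and it is the only place where the term
$D\log\Omega$ of $\fb$ is needed. The sum is less than $0.9\,U$, a contradiction.
\end{proof}

\subsection{Conclusion}
Put $x=e^{-1/(n\eta)}=e^{-1/(2\mu)}$ and $\Phi=\sum_{T\ge1}x^T\chi(T)$. If
$T\le22n\mu$, then $T+2J\mu\le T_0$. So we may apply Proposition \ref{p:extra} $J$
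times, and then \eqref{e:up}:
\[
\rk_V(S_1,T)\le2^J\rk_V(S_0,T+2J\mu)\le2^JS_0\,\chi(T+2J\mu).
\]
Hence
\[
\sum_{T\le22n\mu}x^T\rk_V(S_1,T)\le(2e)^JS_0\Phi=(e/16)^JS_1\Phi .
\]
For the other values of $T$, consider the series
\[
\sum_{T\ge1}X^{T-1}\chi(T)=(1-X)^{-1}\prod_{i\in\mathcal B}(1-X^{w_i})^{-1}.
\]
Its value at $x^{1/2}$ is at most $2^{n+2}$ times its value at $x$. With
\eqref{e:up}, this gives
\[
\sum_{T>22n\mu}x^T\rk_V(S_1,T)\le x^{11n\mu}\,2^{n+2}S_1\Phi=2^{n+2}e^{-11n/2}S_1\Phi .
\]
Comparing these two bounds with \eqref{e:low} for $S=S_1$, we find
\[
\tfrac12e^{-\pi^2n/(6t)}\le(e/16)^{n/t+1}+2^{n+2}e^{-11n/2}.
\]
But $e/16<e^{-\pi^2/6}<1/4$ and $2^{n+2}e^{-11n/2}<\frac14e^{-\pi^2n/6}$. So each
term on the right is less than half of the left-hand side. This contradiction
proves \eqref{e:prod}, and with it Theorem \ref{t:main}. \qed

\end{document}
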